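\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\pf}[1]{\medskip\noindent\textbf{Proof of #1:} }
\newcommand{\done}{\hfill$\blacksquare$\medskip}

\begin{document}
\title{Complete Intersection CY Manifolds without Maximal Unipotent Monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The B model of mirror symmetry is computed near a degeneration with maximal unipotent monodromy. Lian, Todorov and Yau constructed such degenerations for Calabi--Yau complete intersections given by a partition of the toric divisors. We show that without the partition they need not exist. In every dimension $n\geq16$ we construct a Calabi--Yau complete intersection of codimension two in a smooth toric variety, which is a very ample anticanonical divisor of a Fano manifold, such that every degeneration in its deformation class satisfies $(T^{M}-id)^{n}=0$ for some $M\geq1$. We also construct a simply connected Calabi--Yau threefold with six moduli and Zariski dense monodromy which has the same property. Both results follow from a criterion in terms of the multiplicities in a fibration.
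\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{General Remarks}

Let $T$ be the monodromy operator on the middle cohomology of a degeneration of $n$ dimensional projective manifolds. Its Jordan blocks have size at most $n+1$. For Calabi--Yau (CY) manifolds, the degenerations which attain this size are the starting point of mirror symmetry. The mirror map and the instanton expansion are defined there \cite{Mo}, and the special Lagrangian fibrations of the Strominger--Yau--Zaslow conjecture are found there \cite{KS,Li}. It is therefore important to know which CY manifolds have such a degeneration.

Lian, Todorov and Yau \cite{LTY} gave a positive answer for complete intersections in toric varieties, provided that the degrees of the equations come from a partition of the toric divisors. Negative answers are known for rigid manifolds, for certain families with unitary monodromy \cite{Ro,GvG,SXZ}, and for some families of threefolds with one parameter \cite{CvS}. These exceptions are special, and they leave open the two standard sources of CY manifolds: complete intersections in toric Fano manifolds, and anticanonical divisors in Fano manifolds.

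We show that maximal unipotent monodromy can be absent in both of these classes, even though the global monodromy group is as large as possible. The failure can be arbitrarily large, in the sense that the chain $\Omega,N\Omega,N^{2}\Omega,\dots$ generated by the holomorphic form under the logarithm $N$ of the monodromy can be forced to stop any given number of steps early. We also give a threefold with several moduli, Zariski dense monodromy and no maximal degeneration. All these statements concern the whole deformation class of the manifold.

The obstruction is geometric. Suppose that a CY manifold is fibred over a projective space. If the manifold degenerates maximally, then so must the base, together with the divisor which records the multiplicities in the fibres. Over $\PP^{1}$, three fibres with components of multiplicities $2,3,3$ already make this impossible.

\subsection{Description of the Paper}

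In \textbf{Section 2} we define the length of a degeneration, and show that the largest length in a deformation class can be computed on any complete algebraic family.

In \textbf{Section 3} we recall the valuations attached to a degeneration, and the canonical bundle formula.

In \textbf{Section 4} we prove the criterion which excludes Jordan blocks of maximal size (Theorem \ref{main}).

In \textbf{Section 5} we construct the complete intersections (Theorem \ref{toric}).

In \textbf{Section 6} we construct the threefold (Theorem \ref{three}).

In \textbf{Section 7} we compare the results and the method with earlier work, and say what remains open.

\section{Basic Definitions and Notations}

\subsection{The Length of a Degeneration}

A \emph{CY manifold} is a simply connected complex projective manifold $X$ of dimension $n\geq3$ with $K_{X}$ trivial and $H^{i}(X,\OO_{X})=0$ for $0<i<n$. Two CY manifolds are \emph{deformation equivalent} if they are joined by a chain of smooth proper families of CY manifolds over connected bases.

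A \emph{degeneration} is a projective morphism $\XX\to\DD$ to a disk which is a smooth family of CY manifolds $X_{t}$ over $\DD^{*}=\DD\setminus0$. After a base change the monodromy $T$ on $H^{n}(X_{t},\QQ)$ is unipotent, and we put $N=\log T$. The monodromy is \emph{maximal unipotent} if $N^{n}\neq0$. Let $F^{n}_{\lim}$ be the smallest step of the limit Hodge filtration. It is a line.

\begin{definition}
The length of a degeneration is the largest integer $\ell$ such that $N^{\ell}F^{n}_{\lim}\neq0$.
\end{definition}

The length is unchanged by base change.

\begin{lemma}\label{length}
\textbf{(i)} $N^{n}\neq0$ if and only if $\ell=n$, and $N^{n-1}\neq0$ if and only if $\ell\geq n-1$.

\textbf{(ii)} If $T$ is unipotent and $\Omega_{t}$ generates the canonical extension of the Hodge bundle $F^{n}$ at $0$, then $\int_{X_{t}}|\Omega_{t}|^{2}$ is comparable to $|\log|t||^{\ell}$ as $t\to0$.
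\end{lemma}

\pf{Lemma \ref{length}} In Deligne's splitting of the limit mixed Hodge structure, $F^{n}_{\lim}=I^{n,b}$ for a single $b\geq0$. The map $N^{b}$ is injective on $I^{n,b}$, and $N^{b+1}$ sends it to $I^{n-b-1,-1}=0$. Hence $b=\ell$. The only Hodge types of weight at least $2n-1$ are $(n,n)$, $(n,n-1)$ and $(n-1,n)$, which gives (i). Since $F^{n}_{\lim}$ has weight $n+\ell$, part (ii) is Schmid's norm estimate \cite[Theorem 6.6]{Sch}. \done

\subsection{The Length of a Deformation Class}

By a \emph{family over $S$} we mean a smooth projective family of CY manifolds over a smooth irreducible quasi-projective variety $S$. It is \emph{complete} at $s$ if its Kodaira--Spencer map at $s$ is onto. In that case it contains all small deformations of $X_{s}$. Let $\ell(S)$ be the largest length of a degeneration induced by a holomorphic map $\DD^{*}\to S$ which is meromorphic at $0$.

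\begin{lemma}\label{curve}
Let $U\subset S$ be a dense Zariski open set. Then $\ell(S)$ is attained at a puncture of a smooth algebraic curve mapping to $U$.
\end{lemma}

\pf{Lemma \ref{curve}} Pass to a finite \'etale cover of $S$ on which the monodromy is trivial modulo $3$. The local monodromies at infinity are then unipotent. Choose a compactification $\bar S$ with simple normal crossing boundary. By \cite{Sch}, $F^{n}$ extends to a line subbundle of the canonical extension of $H^{n}$.

An arc which attains $\ell(S)$ lifts after a base change, and extends to a map $\DD\to\bar S$. Let $p$ be the image of $0$. Take algebraic local coordinates $z_{i}$ at $p$ in which the boundary is $z_{1}\cdots z_{a}=0$, and let $m_{i}$ be the order of $z_{i}$ along the arc for $i\leq a$. Up to a constant, $N$ is $\sum m_{i}\operatorname{Res}_{i}$ acting on the fibre at $p$, where $\operatorname{Res}_{i}$ is the residue of the connection along $z_{i}=0$. So the length depends only on $p$ and the $m_{i}$. Put $m_{i}=1$ for $i>a$. For general constants $c_{i}$, the algebraic curve $z_{i}=c_{i}t^{m_{i}}$ meets $U$ and has the same length. \done

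\begin{proposition}\label{class}
Suppose that a family over $S$ is complete at a point with fibre $X$. Then every degeneration whose smooth fibres are deformation equivalent to $X$ has length at most $\ell(S)$.
\end{proposition}

\pf{Proposition \ref{class}} Suppose first that two families over $S_{1}$ and $S_{2}$ have a common fibre, and that the second is complete there. We claim that $\ell(S_{1})\leq\ell(S_{2})$. The scheme of isomorphisms between their fibres has countably many quasi-projective components, and its image in $S_{1}$ contains a Euclidean open set. So one component $I$ dominates $S_{1}$. By Lemma \ref{curve}, $\ell(S_{1})$ is attained on a curve in the image of $I$. A finite cover of this curve, with finitely many points removed, lifts to $I$ and hence maps to $S_{2}$. This proves the claim.

It follows that $\ell(X):=\ell(S)$ does not depend on the choice of a family complete at $X$. Such families exist. For any projective embedding of a CY manifold, the Euler sequence and the vanishing of $H^{1}(\OO_{X}(1))$ and $H^{2}(\OO_{X})$ give $H^{1}(T_{\PP}|_{X})=0$. Since CY manifolds are unobstructed \cite{Ti,To}, the open part of the Hilbert scheme which parametrizes them is smooth, and its universal family is complete at every point.

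Hence $\ell(X)$ is locally constant in smooth families of CY manifolds. Finally, every degeneration is induced near $0$ by an arc in a Hilbert scheme. \done

\subsection{The Period of a Vanishing Cycle}

\begin{lemma}\label{period}
Let $\XX\to\DD$ have smooth total space, and let the central fibre have an ordinary double point with vanishing cycle $\gamma_{t}$. Let $\Omega$ generate the relative dualizing sheaf near this point. Then $\int_{\gamma_{t}}\Omega_{t}$ is nonzero for small $t\neq0$, and tends to $0$ with $t$.
\end{lemma}

\pf{Lemma \ref{period}} In suitable coordinates $t=\sum z_{i}^{2}$, $\gamma_{t}=\sqrt{t}\,S^{n}$ and $\Omega=u(z)\,dz/dt$ with $u(0)\neq0$. The integral is $t^{(n-1)/2}(c+o(1))$ with $c\neq0$. \done

\section{Review of Log Discrepancies and the Canonical Bundle Formula}

\subsection{The Valuations Attached to a Degeneration}

Let $\Delta$ be a $\QQ$-divisor on a smooth variety $W$, with coefficients of any sign. We write $A_{W,\Delta}(v)$ for the log discrepancy of a positive multiple $v$ of a divisorial valuation. Thus $A_{W,\Delta+D}(v)=A_{W,\Delta}(v)-v(D)$. If $\Delta$ is reduced with simple normal crossings, then $A_{W,\Delta}\geq0$, and equality holds only for valuations which are monomial at the generic point of a stratum of $\Delta$.

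Let $\pi:W\to C$ be a morphism from a smooth projective variety onto a smooth curve. Suppose that the general fibre is a CY manifold, and that the fibre $W_{0}=\sum W_{i}$ over a point $0\in C$ is reduced with simple normal crossings. Let $t$ be a rational function on $C$ which is a local coordinate at $0$.

The sheaf $\pi_{*}\omega_{W/C}$ is the canonical extension of $F^{n}$ at $0$ \cite{St}. Choose a rational section $\Omega$ which generates it there, and put
\[
\omega=\Omega\wedge\frac{dt}{t},\qquad\Delta=-\operatorname{div}(\omega).
\]
No component of $\Delta$ dominates $C$. Near $W_{0}$ we have $\Delta=\sum(1-a_{i})W_{i}$ with $a_{i}\geq0$. In particular $(W,\Delta)$ is log canonical near $W_{0}$. The next lemma is well known \cite{KS,NX,BJ}.

\begin{lemma}\label{vals}
Suppose that the degeneration at $0$ has length $k\geq1$. Then there are valuations $v_{\alpha}$ of $\CC(W)$, for $\alpha\in\mathbb{R}_{>0}^{k+1}$, with the following properties.
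\begin{enumerate}
\item $v_{\alpha}(t)>0$, and $v_{\alpha}(\varphi)$ is continuous in $\alpha$ for each $\varphi\in\CC(W)^{*}$.
\item If $\alpha$ is rational, then $v_{\alpha}$ is a multiple of a divisorial valuation and $A_{W,\Delta}(v_{\alpha})=0$.
\item If the coordinates of $\alpha$ are linearly independent over $\QQ$, then $v_{\alpha}$ has rational rank $k+1$.
\end{enumerate}
\end{lemma}

\pf{Lemma \ref{vals}} Cover $W_{0}$ by finitely many polydisks in which $t=z_{0}\cdots z_{p}$, and put $x_{i}=-\log|z_{i}|$. The integral of $|\Omega_{t}|^{2}$ over such a polydisk is at most a constant times the integral of $\exp(-2\sum a_{i}x_{i})$ over the simplex $x_{i}\geq0$, $\sum x_{i}=-\log|t|$. If $b$ of these $a_{i}$ vanish, this is $O(|\log|t||^{\max(b-1,0)})$.

By Lemma \ref{length}(ii), some $k+1$ components with $a_{i}=0$ have a common point. Take for $v_{\alpha}$ the monomial valuation with weights $\alpha$ at the generic point of a component of their intersection. \done

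\subsection{The Canonical Bundle Formula}

Let $h:W\dashrightarrow\YY$ be a dominant rational map of smooth projective varieties. Let $\omega$ be a nonzero rational form of top degree on $W$, and put $\Delta=-\operatorname{div}(\omega)$. For a prime divisor $P$ on a birational model of $\YY$ define
\begin{equation}\label{cP}
c_{P}=\inf_{E}\ \frac{A_{W,\Delta}(\ord_{E})}{e},
\end{equation}
where $E$ runs over the divisors over $W$ such that $\ord_{E}$ restricts to $e\cdot\ord_{P}$ on $\CC(\YY)$ with $e>0$. This is the log canonical threshold of the pullback of $P$ over the generic point of $P$. We use the following case of Ambro's theorem \cite[Theorem 0.2]{Am}.

\begin{theorem}\label{cbf}
Suppose that the general fibre of a resolution of $h$ is connected and has geometric genus one, and that $\omega$ has no poles over the generic point of $\YY$. Then there is a smooth projective birational model of $\YY$ with the following property. On it, and on every smooth projective model $\YY'$ above it,
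\[
K_{\YY'}+B'+M'\sim_{\QQ}0,\qquad B'=\sum_{P\subset\YY'}(1-c_{P})P,
\]
where $M'$ is a nef $\QQ$-divisor.
\end{theorem}

The rank one hypothesis of \cite{Am} is here the condition on the geometric genus.

\section{A Criterion for the Absence of Jordan Blocks of Maximal Size}

\subsection{Statement of the Criterion}

Fix $1\leq r<n$. Let $Y\cong\PP^{r}$ be the hyperplane $u_{0}+\dots+u_{r+1}=0$ in $\PP^{r+1}$. The $r+2$ hyperplanes $H_{j}=\{u_{j}=0\}$ of $Y$ are in general position.

\begin{definition}\label{type}
Let $d_{0},\dots,d_{r+1}\geq2$ be integers. A dominant rational map $h:X\dashrightarrow Y$ has type $(d_{0},\dots,d_{r+1})$ if:
\begin{enumerate}
\item The general fibre of a resolution of $h$ is connected and has geometric genus one.
\item Every prime divisor of $Y$ is dominated by a prime divisor of $X$.
\item Each $H_{j}$ is dominated by a prime divisor of $X$ along which $h^{*}H_{j}$ has multiplicity at least $d_{j}$.
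\end{enumerate}
\end{definition}

For a morphism with connected fibres from a CY manifold, the first two conditions always hold.

\begin{theorem}\label{main}
Let $\XX\to S$ be a family of $n$ dimensional CY manifolds which is complete at some point. Let $h:\XX\dashrightarrow Y$ be a rational map whose restriction to every fibre over a dense Zariski open subset of $S$ has type $(d_{0},\dots,d_{r+1})$. Put
\[
\delta=\sum_{j=0}^{r+1}\frac{1}{d_{j}}-1,\qquad\kappa=\min_{j}\frac{1}{d_{j}}.
\]
Let $\ell$ be the length of any degeneration in the deformation class of the fibres.

\textbf{i.} If $\delta<\kappa$, then $\ell\leq n-r$.

\textbf{ii.} If $\delta=\kappa$, then $\ell\leq n-r+1$.
\end{theorem}

\subsection{Proof of Theorem \ref{main}}

By Proposition \ref{class} and Lemma \ref{curve}, it is enough to consider a degeneration of length $k\geq1$ over an algebraic curve $C$ whose general fibre has a map of the given type. After semistable reduction \cite{KKMS} we have $\pi:W\to C$, $\omega$ and $\Delta$ as in Section 3.1.

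Put $\YY=Y\times C$ and $Y_{0}=Y\times0$, and write $H_{j}$ also for $H_{j}\times C$. The map $h$ induces a dominant rational map $W\dashrightarrow\YY$, to which Theorem \ref{cbf} applies. For a divisorial valuation $w$ of $\CC(\YY)$ with centre in $Y_{0}$, put
\[
w_{j}=w(H_{j}),\qquad A(w)=A_{\YY,\,Y_{0}+\sum H_{j}}(w).
\]
These numbers are nonnegative. We shall determine which $w=\ord_{P}$ can have $c_{P}\leq0$. This takes three Lemmas.

\begin{lemma}\label{coeff}
We have $c_{Y_{0}}\geq0$ and $c_{H_{j}}\leq1/d_{j}$. For every prime divisor $P\subset\YY$ which dominates $C$ we have $c_{P}\leq1$.
\end{lemma}

\pf{Lemma \ref{coeff}} The first inequality holds because $(W,\Delta)$ is log canonical near $W_{0}$.

Let $P$ dominate $C$, and let $W^{\circ}$ be the domain of the map to $\YY$. Its complement has codimension at least two in $W$, and also in a general fibre $X_{t}$. The components of the pullback of $P$ to $W^{\circ}$ cut out reduced divisors on $X_{t}$, no two of which have a common component. A component which does not dominate $P$ cuts out a divisor whose image in $Y$ has codimension at least two. So by condition 2 of Definition \ref{type}, some component $E$ dominates $P$. For $P=H_{j}$, condition 3 gives such an $E$ of multiplicity at least $d_{j}$. Since $E$ dominates $C$, we have $A_{W,\Delta}(\ord_{E})=1$. Now use (\ref{cP}). \done

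\begin{lemma}\label{approx}
Let $w=\ord_{P}$ have centre in $Y_{0}$. There is a constant $a$ with the following property. For every rational $\varepsilon>0$ there is an effective $\QQ$-divisor $D$ on $\YY$, which does not contain $Y_{0}$ and has degree $\delta+a\varepsilon$ on $Y_{0}$, such that
\[
c_{P}\geq A(w)+\sum_{j}\frac{w_{j}}{d_{j}}-w(D).
\]
\end{lemma}

\pf{Lemma \ref{approx}} Take a model $\nu:\YY'\to\YY$ as in Theorem \ref{cbf} on which $P$ is a divisor. Let $L'$ be an ample divisor on $\YY'$, let $L=\nu_{*}L'$, and let $a$ be the degree of $L$ on $Y_{0}$. By the negativity lemma, $E_{0}=\nu^{*}L-L'$ is effective and exceptional.

Since $M'+\varepsilon L'$ is ample, it is $\QQ$-linearly equivalent to an effective $\Theta'$ which contains neither $P$ nor the strict transform of $Y_{0}$. Put $B=\nu_{*}B'$ and $\Theta=\nu_{*}\Theta'$. The divisor $K_{\YY'}+B'+\Theta'+\varepsilon E_{0}$ is $\QQ$-linearly equivalent to $\varepsilon\nu^{*}L$. It is therefore the pullback of its direct image:
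\[
K_{\YY'}+B'+\Theta'+\varepsilon E_{0}=\nu^{*}(K_{\YY}+B+\Theta).
\]
Comparing the coefficients of $P$ gives $c_{P}\geq A_{\YY,B+\Theta}(w)$.

By Lemma \ref{coeff}, up to fibres of $\YY\to C$ other than $Y_{0}$,
\[
B+\Theta=bY_{0}+\sum_{j}\Big(1-\frac{1}{d_{j}}\Big)H_{j}+D,
\]
where $b\leq1$, and $D$ is effective and contains no fibre. This gives the inequality. Since $K_{\YY}+B+\Theta\sim_{\QQ}\varepsilon L$, the degree of $D$ on $Y_{0}$ is
\[
r+1+a\varepsilon-\sum_{j}\Big(1-\frac{1}{d_{j}}\Big)=\delta+a\varepsilon.
\]
\done

\begin{lemma}\label{mult}
Let $D$ be an effective $\QQ$-divisor on $\YY$ which does not contain $Y_{0}$ and has degree $e$ on $Y_{0}$. Let $w$ be a divisorial valuation with centre in $Y_{0}$.

\textbf{(i)} $w(D)\leq e\,\big(A(w)+\sum_{j}w_{j}\big)$.

\textbf{(ii)} If $A(w)=0$, then $w(D)\leq e\max_{j}w_{j}$.
\end{lemma}

\pf{Lemma \ref{mult}} If $e=0$, then $D$ misses $Y_{0}$ and there is nothing to prove. Otherwise $e^{-1}D|_{Y_{0}}$ has multiplicity at most one at every point, so it is log canonical. By inversion of adjunction \cite{Ka}, $(\YY,Y_{0}+e^{-1}D)$ is log canonical near $Y_{0}$. Since $A_{\YY,Y_{0}}(w)=A(w)+\sum w_{j}$, this proves (i).

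If $A(w)=0$, then $w$ is monomial along a stratum. This stratum lies on at most $r$ of the $H_{j}$. So we may choose $r+1$ of the $u_{j}$ as homogeneous coordinates on $Y$ in such a way that $w$ is monomial in $t$ and the corresponding affine coordinates. A multiple $qD$ is defined near $Y_{0}$ by a form of degree $qe$ with coefficients in $\OO_{C,0}$, and one of these coefficients is a unit. The value of $w$ on the corresponding monomial is at most $qe\max w_{j}$. This proves (ii). \done

\noindent\textbf{The End of the Proof of Theorem \ref{main}:} Assume $\delta\leq\kappa$, so that $\delta\leq1/2$. Let $w=\ord_{P}$ have centre in $Y_{0}$, and suppose that $c_{P}\leq0$. Combine Lemma \ref{approx} with Lemma \ref{mult}(i), and let $\varepsilon\to0$. We get
\[
0\geq(1-\delta)A(w)+\sum_{j}\Big(\frac{1}{d_{j}}-\delta\Big)w_{j}.
\]
All the terms on the right are nonnegative. Hence $A(w)=0$, and $w$ is monomial. If $\delta<\kappa$, all the $w_{j}$ vanish too, and $w=\ord_{Y_{0}}$. If $\delta=\kappa$, we use Lemma \ref{mult}(ii) instead and get
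\[
0\geq\sum_{j}\frac{w_{j}}{d_{j}}-\delta\max_{j}w_{j}\geq\delta\Big(\sum_{j}w_{j}-\max_{j}w_{j}\Big).
\]
So at most one $w_{j}$ is positive, and $w$ is monomial with respect to $Y_{0}$ and a single $H_{j}$.

Now let $v_{\alpha}$ be the valuations of Lemma \ref{vals}, and let $w_{\alpha}$ be their restrictions to $\CC(\YY)$. For rational $\alpha$, the valuation $w_{\alpha}$ is nontrivial because $w_{\alpha}(t)>0$. It is then a multiple of some $\ord_{P}$, and $c_{P}\leq0$ by (\ref{cP}). So $w_{\alpha}$ has the form just found.

The same is true for every real $\alpha$. Indeed, approximate $\alpha$ by rational points, and pass to a subsequence along which the index $j$ is constant. The weights on $Y_{0}$ and $H_{j}$ converge, and a monomial valuation depends continuously on its weights. Thus $w_{\alpha}$ has rational rank one in case \textbf{i}, and at most two in case \textbf{ii}.

Choose $\alpha$ with linearly independent coordinates. The extension $\CC(W)/\CC(\YY)$ has transcendence degree $n-r$. Abhyankar's inequality gives
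\[
k+1=\operatorname{rat.rk}v_{\alpha}\leq\operatorname{rat.rk}w_{\alpha}+n-r.
\]
Theorem \ref{main} is proved. \done

\section{Complete Intersections in Toric Varieties without Maximal Unipotent Monodromy}

\subsection{Construction of the Family}

Fix integers $d\geq3$ and $m_{0},\dots,m_{d}\geq d$. Let $R$ be the polynomial ring in the variables $x_{i}$, $y_{i}$, $s_{ij}$, where $0\leq i\leq d$ and $0\leq j\leq m_{i}$. Grade it by the free abelian group with basis $\xi,\eta,h_{0},\dots,h_{d}$, putting
\[
\deg x_{i}=\xi-dh_{i},\qquad\deg y_{i}=\eta+h_{i},\qquad\deg s_{ij}=h_{i}.
\]
Let $\Sigma\subset\operatorname{Spec}R$ be the union of the linear spaces $\{x=0\}$, $\{y=0\}$ and $\{s_{i0}=\dots=s_{im_{i}}=0\}$. The torus $(\CC^{*})^{d+3}$ acts freely on the complement of $\Sigma$. The quotient $\mathbf{P}$ is a smooth projective toric variety. It is the fibre product of two $\PP^{d}$-bundles over $\prod\PP^{m_{i}}$.

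The monomials $u_{i}=x_{i}y_{i}^{d}$ all have degree $L=\xi+d\eta$. Define
\[
F=\{g=0\}\subset\mathbf{P},\qquad g=x_{0}y_{0}^{d}+\dots+x_{d}y_{d}^{d}.
\]
The variables $s_{ij}$ do not occur in $g$. Their role is to prevent any other monomial from having degree $L$. We put $n=\dim F-1=\sum m_{i}+2d-2$. For a given $d$, this takes every value $n\geq d^{2}+3d-2$.

\begin{theorem}\label{toric}
The variety $F$ is a Fano manifold with $-K_{F}$ very ample. Every smooth $X\in|-K_{F}|$ is an $n$ dimensional CY manifold, and a complete intersection of two hypersurfaces in $\mathbf{P}$. If all $m_{i}\geq2d$, then $\mathbf{P}$ is Fano. Moreover:

\textbf{i.} Every degeneration in the deformation class of $X$ has length at most $n-d+2$. In particular $N^{n}=0$, and if $d\geq4$ then $N^{n-1}=0$.

\textbf{ii.} The monodromy group of the family of smooth members of $|-K_{F}|$ is Zariski dense in the symplectic or orthogonal group of the vanishing cohomology.
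\end{theorem}

The case $d=3$ gives examples in every dimension $n\geq16$. For $n\geq28$ the ambient toric variety can be taken to be Fano.

\subsection{Proof of Theorem \ref{toric}}

\begin{lemma}\label{fano}
The variety $F$ is smooth and simply connected, $h^{p,q}(F)=0$ for $p\neq q$, and $-K_{F}$ is very ample. If all $m_{i}\geq2d$, then $-K_{\mathbf{P}}$ is ample.
\end{lemma}

\pf{Lemma \ref{fano}} The equation $g$ is linear in $x$, and its coefficients $y_{i}^{d}$ have no common zero. So $F$ is a projective bundle over a projective bundle over $\prod\PP^{m_{i}}$. This proves the first assertions.

Put $\eta'=\eta+\sum h_{i}$. The classes $h_{i}$, $\xi$ and $\eta'$ are base point free, since
\[
\xi=\deg x_{i}+dh_{i},\qquad\eta'=\deg y_{i}+\sum_{j\neq i}h_{j}.
\]
No curve has degree zero on all of them. Hence every integral combination of them with positive coefficients is ample, and so very ample on the smooth toric variety $\mathbf{P}$. Adding the degrees of the variables gives
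\begin{align*}
-K_{\mathbf{P}}&=(d+1)\xi+(d+1)\eta'+\sum(m_{i}+1-2d)h_{i},\\
-K_{\mathbf{P}}-L&=d\xi+\eta'+\sum(m_{i}+1-d)h_{i}.
\end{align*}
The second class restricts to $-K_{F}$. \done

\begin{lemma}\label{sections}
For every class $D\in\operatorname{Pic}\mathbf{P}$ we have $H^{0}(F,D)=(R/g)_{D}$ and $H^{1}(F,D)=0$. For every smooth $X\in|-K_{F}|$,
\[
\bigoplus_{k\geq0}H^{0}(X,kL)=\bigoplus_{k\geq0}H^{0}(F,kL)=\CC[u_{0},\dots,u_{d}]/(u_{0}+\dots+u_{d}).
\]
\end{lemma}

\pf{Lemma \ref{sections}} The affine hypersurface $\hat F=\operatorname{Spec}R/g$ is Cohen--Macaulay, and $\Sigma$ meets it in codimension at least $d\geq3$. Therefore $H^{0}(\hat F\setminus\Sigma,\OO)=R/g$ and $H^{1}(\hat F\setminus\Sigma,\OO)=0$. Taking weight spaces gives the first assertion.

Define a linear form $\lambda$ on the grading group by $\lambda(h_{i})=1$, $\lambda(\eta)=-1$ and $\lambda(\xi)=d$. It vanishes on $L$ and on the degrees of $x_{i}$ and $y_{i}$. It equals one on the degree of $s_{ij}$. So a monomial of degree $kL$ contains no $s_{ij}$. Comparing the coefficients of the $h_{i}$ then shows that it is a monomial of degree $k$ in the $u_{i}$. This computes $H^{0}(F,kL)$.

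Finally $\lambda(kL+K_{F})<0$, so that $H^{0}(F,kL+K_{F})=0$. Since $H^{1}(F,kL+K_{F})=0$ as well, restriction to $X$ is an isomorphism. \done

By these Lemmas, adjunction and the Lefschetz theorem, a smooth $X\in|-K_{F}|$ is a CY manifold cut out in $\mathbf{P}$ by $g$ and one more equation.

\begin{proposition}\label{complete}
The family of smooth members of $|-K_{F}|$ is complete at every point.
\end{proposition}

\pf{Proposition \ref{complete}} The toric Euler sequence \cite{BC} presents $T_{\mathbf{P}}$ as the quotient of a sum of line bundles by $\OO^{d+3}$. By Lemma \ref{sections} and the vanishing of $H^{2}(\OO_{F})$, we get $H^{1}(T_{\mathbf{P}}|_{F})=0$. The map $H^{0}(T_{\mathbf{P}}|_{F})\to H^{0}(F,L)$ is onto, because it sends $x_{i}\,\partial/\partial x_{i}$ to $u_{i}$. Hence $H^{1}(T_{F})=0$.

We also have $H^{2}(T_{F}\otimes K_{F})=H^{2}(\Omega_{F}^{n})=0$. So $H^{1}(T_{F}|_{X})=0$, and $H^{0}(X,-K_{F})\to H^{1}(T_{X})$ is onto. Since $H^{1}(\OO_{F})=0$, every section of $-K_{F}$ on $X$ extends to $F$. \done

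\begin{proposition}\label{hastype}
For general $X\in|-K_{F}|$, the map $h=(u_{0}:\dots:u_{d})$ from $X$ to $Y\cong\PP^{d-1}$ has type $(d,\dots,d)$.
\end{proposition}

\pf{Proposition \ref{hastype}} The map is dominant by Lemma \ref{sections}. The common zeros of the $u_{i}$ have codimension $d+1$ in $\mathbf{P}$, hence codimension at least two in $X$. We check the three conditions of Definition \ref{type}.

\textbf{1.} Let $\tilde h:\tilde X\to Y$ be a resolution of $h$. The rank $\rho$ of $\tilde h_{*}\omega_{\tilde X}$ is the sum of the geometric genera of the components of a general fibre. Each of these genera is positive, because $K_{\tilde X}$ is effective. As $K_{X}$ is trivial, there is an inclusion
\[
H^{0}\big(Y,\tilde h_{*}\omega_{\tilde X}\otimes\OO(k)\big)\subset H^{0}(X,kL)=H^{0}(Y,\OO(k)).
\]
Letting $k\to\infty$ gives $\rho\leq1$.

\textbf{2.} Let $\{p=0\}$ be a prime divisor of $Y$ which is not dominated by any prime divisor of $X$. Then the components of the divisor of $p(u)$ on $X$ map into a closed set of codimension at least two in $Y$. Choose a form $q$ of positive degree which vanishes on this set and is not divisible by $p$. For large $e$, the quotient $q(u)^{e}/p(u)$ is a regular section of a positive multiple of $L$ on $X$. By Lemma \ref{sections}, $p$ divides $q^{e}$. This is a contradiction.

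\textbf{3.} Consider the locus in $F$ where $y_{i}=0$ and all the other variables are nonzero. It dominates $H_{i}$, with fibres of positive dimension. A general member of a very ample system meets a general one of these fibres. So a component of $X\cap\{y_{i}=0\}$ dominates $H_{i}$. Along this component $u_{i}=x_{i}y_{i}^{d}$ vanishes to order at least $d$, while the other $u_{j}$ do not vanish. \done

\pf{Theorem \ref{toric} i} By Propositions \ref{complete} and \ref{hastype}, Theorem \ref{main} applies with $r=d-1$. Here $\delta=(d+1)/d-1=1/d=\kappa$. So every degeneration has length at most $n-d+2$. The statements about $N$ follow from Lemma \ref{length}(i). \done

\pf{Theorem \ref{toric} ii} Take a Lefschetz pencil in $|-K_{F}|$. The vanishing cohomology contains $H^{n,0}(X)$, so the pencil has a nodal member. By \cite[4.4.1]{D2}, the monodromy group is either Zariski dense or finite.

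If it were finite, the theorem of the fixed part \cite{Sch} would make $H^{n,0}$ a flat subbundle. The ratio $|\int_{\gamma_{t}}\Omega_{t}|^{2}/\int_{X_{t}}|\Omega_{t}|^{2}$ would then be constant near the nodal member. The denominator is bounded below, so this contradicts Lemma \ref{period}. Theorem \ref{toric} is proved. \done

\section{A Threefold with Dense Monodromy and No Maximal Degeneration}

\subsection{Construction of the Family}

Identify $\PP^{1}$ with the conic $Q=\{a_{0}^{2}+a_{1}^{2}+a_{2}^{2}=0\}$ by
\[
z\mapsto\big(2z:z^{2}-1:\sqrt{-1}\,(z^{2}+1)\big).
\]
Let $G\cong A_{4}$ be the subgroup of $SO(3)$ generated by the even sign changes and the cyclic permutation of the coordinates. Its three involutions are conjugate to $z\mapsto-z$. Their fixed points $0,\infty,\pm1,\pm\sqrt{-1}$ form one orbit. The map $Q\to Q/G\cong\PP^{1}$ has three branch points, with indices $2,3,3$.

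Let $G$ act diagonally on $Z=Q^{4}$, with the natural action on $-K_{Z}$. Let $\tilde X\subset Z$ be the zero set of a general invariant section of $-K_{Z}$. It has multidegree $(2,2,2,2)$.

\begin{theorem}\label{three}
The threefold $\tilde X$ is smooth, and $\tilde X/G$ has ten singular points, all of type $\frac13(1,1,1)$. Its crepant resolution $X$ is a CY manifold with $h^{1,1}=14$ and $h^{2,1}=6$. Moreover:

\textbf{i.} Every degeneration in the deformation class of $X$ satisfies $N^{3}=0$.

\textbf{ii.} The monodromy group of the family is Zariski dense in $Sp(H^{3}(X,\CC))=Sp_{14}(\CC)$.
\end{theorem}

\subsection{Proof of Theorem \ref{three}}

We first write down some invariant sections. The coordinates $a_{i}$ form a basis of $H^{0}(Q,-K_{Q})$, compatibly with the action of $SO(3)$. Let $\zeta=e^{2\pi\sqrt{-1}/3}$ and $\beta_{j}(a,b)=\sum_{i}\zeta^{ij}a_{i}b_{i}$. The sign changes fix $\beta_{j}$, and the cyclic permutation multiplies $\beta_{j}$ and $\beta_{-j}$ by inverse scalars. So each product $\beta_{j}(a,b)\beta_{-j}(c,e)$ is an invariant section of $-K_{Z}$. In affine coordinates,
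\[
\beta_{0}=-2(z-w)^{2},\qquad\beta_{\pm1}=U\pm\sqrt{-3}\,V,
\]
where $U=z^{2}+4zw+w^{2}$ and $V=1+z^{2}w^{2}$. Write $U_{ij}=U(z_{i},z_{j})$ and $V_{ij}=V(z_{i},z_{j})$. We obtain the invariant sections
\begin{gather*}
R=(z_{1}-z_{2})^{2}(z_{3}-z_{4})^{2},\qquad J=U_{12}V_{34}-V_{12}U_{34},\\
I=U_{12}U_{34}+3V_{12}V_{34}.
\end{gather*}
Let $\Lambda$ be the span of $R$, $J$ and their images under permutations of the four factors. Let $O$ be the orbit of the point $p=(0,0,0,0)$. It has six points.

\begin{lemma}\label{base}
\textbf{(i)} At every base point of $\Lambda$, three of the four coordinates coincide.

\textbf{(ii)} At every base point outside $O$, some member of $\Lambda$ is smooth.

\textbf{(iii)} The only base points fixed by an involution of $G$ are the points of $O$.

\textbf{(iv)} A general member of $\Lambda$ has an ordinary double point at each point of $O$, and no other singular point.
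\end{lemma}

\pf{Lemma \ref{base}} At a base point, for each of the three ways of splitting the coordinates into two pairs, one of the pairs consists of equal points. This forces three coordinates to coincide, which is (i).

By symmetry we may assume that the base point is $(z,z,z,w)$. A direct calculation gives
\[
J(z,z,z,w)=(z-w)\,\big((1-5z^{4})\,w+5z-z^{5}\big).
\]
For each $z\in\PP^{1}$, the second factor is a nonzero linear form in $w$. Its root equals $z$ exactly when $z=\infty$ or $z^{5}=z$, that is, when $z$ is fixed by an involution. If $z$ is such a point, the base point is $(z,z,z,z)\in O$. This gives (iii). For every other $z$ the two roots are simple, so $\partial J/\partial z_{4}\neq0$ at the base point. This gives (ii).

Every member of $\Lambda$ vanishes to second order at $p$. The quadratic part of $J$ at $p$ is $U_{12}-U_{34}$, which is nondegenerate. Together with (ii) and Bertini's theorem this gives (iv). \done

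\begin{proposition}\label{hodge}
The threefold $X$ is a CY manifold with $h^{1,1}=14$ and $h^{2,1}=6$. The family obtained by varying the invariant section is complete.
\end{proposition}

\pf{Proposition \ref{hodge}} Since $I(p)=3$, the base points of the full invariant system are base points of $\Lambda$ outside $O$. By Lemma \ref{base}, $\tilde X$ is smooth and contains no fixed point of an involution. Its holomorphic form $\Omega$, the residue of the inverse of an invariant section of $-K_{Z}$, is invariant.

An element $\sigma$ of order three has two fixed points on $Q$, with multipliers $\zeta$ and $\zeta^{-1}$. So it has sixteen fixed points on $Z$. Six of them have two coordinates of each kind, and by Lemma \ref{base}(i) these do not lie on $\tilde X$. At the other ten, $\sigma$ acts nontrivially on the fibre of $-K_{Z}$, so they do lie on $\tilde X$. At such a point the three eigenvalues of $\sigma$ on the tangent space of $\tilde X$ are primitive cube roots of unity with product one. Hence they are equal.

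There are four subgroups of order three. So exactly forty points of $\tilde X$ have a nontrivial stabilizer, and they form ten orbits. Blow up these points and divide by $G$. The result $X$ is smooth, and $\Omega$ descends to a form on $X$ without zeros. The threefold $\tilde X$ is simply connected, and $G$ is generated by elements with fixed points. So $X$ is simply connected \cite{Ar}.

The group $G$ acts trivially on $H^{2}(\tilde X)=H^{2}(Z)$. Hence $h^{2,0}(X)=0$ and $h^{1,1}(X)=4+10=14$. Since $\chi(\tilde X)=-128$, we get
\[
\chi(X)=\frac{-128-40}{12}+10\cdot3=16,
\]
and so $h^{2,1}(X)=6$.

We have $H^{1}(T_{Z})=0$ and $H^{2}(T_{Z}\otimes K_{Z})=H^{2}(\Omega_{Z}^{3})=0$. As in Proposition \ref{complete}, the map $H^{0}(Z,-K_{Z})\to H^{1}(T_{\tilde X})$ is onto. It is equivariant, so it is onto on invariants. Therefore the derivatives of $\Omega$ in our family span $H^{2,1}(\tilde X)^{G}$ modulo $H^{3,0}$. The variations of Hodge structure $H^{3}(\tilde X)^{G}$ and $H^{3}(X)$ are the same. So the Kodaira--Spencer map of $X$ is onto. \done

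\pf{Theorem \ref{three} i} The first projection gives a morphism $X\to Q/G\cong\PP^{1}$ whose general fibre is a K3 surface. The map $\tilde X\to\tilde X/G$ is \'etale outside a finite set. So the fibres over the three branch points have components of multiplicities at least $2,3,3$. Here
\[
\delta=\tfrac12+\tfrac13+\tfrac13-1=\tfrac16<\tfrac13=\kappa.
\]
By Theorem \ref{main} and Proposition \ref{hodge}, every degeneration has length at most two. Lemma \ref{length}(i) gives $N^{3}=0$. \done

\pf{Theorem \ref{three} ii} We first find a transvection in the monodromy group. We may compute this group on $\mathcal{H}=H^{3}(\tilde X,\CC)^{G}$, over the space of all smooth invariant hypersurfaces.

Take a general $f\in\Lambda$ and consider the family $f+tI=0$. By Lemma \ref{base}(iv), and since $I(p)\neq0$, its total space is smooth near $t=0$ and its central fibre has six nodes. By Lemma \ref{period}, the invariant form $\Omega$ has a nonzero period on each vanishing cycle. The group $G$ permutes the six cycles up to sign. So we can orient them in such a way that their periods are equal, and then $G$ permutes their classes. Their sum $\gamma$ is invariant and has a nonzero period. By the Picard--Lefschetz formula, the local monodromy on $\mathcal{H}$ has logarithm
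\[
N(x)=\pm\tfrac16\langle x,\gamma\rangle\gamma,
\]
which has rank one.

Let $\mathfrak{g}$ be the Lie algebra of the Zariski closure of the monodromy group. It contains $N$ and acts semisimply on $\mathcal{H}$. On a finite cover of the base, the isotypic components of $\mathcal{H}$ are complex subvariations of Hodge structure \cite[1.12, 1.13]{D3}.

Since $N$ has rank one, it is nonzero on exactly one isotypic component $\mathcal{H}_{1}$, and $\mathcal{H}_{1}$ is irreducible. This component contains $\gamma$, so it is stable under complex conjugation. The other components lie in $\ker N=\gamma^{\perp}$. The line $H^{3,0}$ lies in one of the components and is not orthogonal to $\gamma$. So it lies in $\mathcal{H}_{1}$. By completeness, the flat subbundle $\mathcal{H}_{1}$ contains $H^{2,1}$ too. By conjugation, $\mathcal{H}_{1}=\mathcal{H}$.

Let $\mathfrak{l}$ be the ideal of $\mathfrak{g}$ spanned by the conjugates of $N$ under the identity component of the Zariski closure. Since $\mathcal{H}$ is irreducible for $\mathfrak{g}$, it is isotypic for $\mathfrak{l}$. It is then irreducible for $\mathfrak{l}$, because $N$ has rank one. An irreducible subalgebra of $\mathfrak{sp}(\mathcal{H})$ generated by maps of the form $x\mapsto\langle x,\gamma'\rangle\gamma'$ is all of $\mathfrak{sp}(\mathcal{H})$ \cite[5.11]{D1}. Theorem \ref{three} is proved. \done

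\section{Comparisons}

\subsection{Relationship with the Construction of Lian, Todorov and Yau}

In \cite{LTY} the toric divisors are partitioned into sets $\pi_{1},\dots,\pi_{k}$, the $i$-th equation $F_{i}$ has the degree of $\prod_{\rho\in\pi_{i}}x_{\rho}$, and the family $tF_{i}=\prod_{\rho\in\pi_{i}}x_{\rho}$ is shown to have a Jordan block of size $n+1$. In Section 5 no such partition exists, because the only monomials of degree $L$ are the $x_{i}y_{i}^{d}$, and none of them is square free.

Theorem \ref{toric} shows that the partition cannot be dispensed with, even in a toric Fano manifold and even if one allows degenerations which have nothing to do with the toric embedding. For a hypersurface the partition is trivial, so codimension two is the first case in which this can happen.

\subsection{Comparison with Earlier Examples and Methods}

Rohde \cite{Ro} found threefolds with an automorphism of order three which extends to all deformations and rules out maximal unipotent monodromy. Garbagnati and van Geemen \cite{GvG} studied a family of this kind through its Picard--Fuchs equation. Sheng, Xu and Zuo \cite{SXZ} gave families in higher dimensions whose Yukawa coupling has length one. In these examples the holomorphic form lies in a proper complex subvariation, and the monodromy is unitary. The density statements in Theorems \ref{toric} and \ref{three} exclude this mechanism.

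Cynk and van Straten \cite{CvS} found one-parameter families of double octics without a maximally unipotent point by computing their Picard--Fuchs operators. Theorem \ref{main} needs no such computation and does not depend on the number of moduli. To our knowledge, Theorem \ref{toric} gives the first examples among anticanonical divisors of Fano manifolds, and Theorem \ref{three} gives the first threefold with several moduli and Zariski dense monodromy.

The tools in Section 4 are known. The relation between the length and the valuations of Lemma \ref{vals} belongs to the theory of the essential skeleton \cite{KS,NX,BJ}, whose dimension is the length. The special role of the triple $(2,3,3)$ is familiar from Shokurov's theory of complements \cite{Sh}, and restrictions on the strata of log CY structures are studied under the name of coregularity in \cite{FFMP}. The hypersurfaces $\sum x_{i}y_{i}^{d}=0$ in $\PP^{d}\times\PP^{d}$, and the multiplicities of their torus quotients, appear in work on K\"ahler--Einstein metrics \cite{Su,Ca}. Those hypersurfaces can be deformed, and the multiplicities then disappear. The twist by the classes $h_{i}$ in Section 5 removes these deformations while keeping the Fano condition.

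\subsection{Relationship with Mirror Symmetry and the SYZ Conjecture}

On the A side of a mirror pair, the monodromy logarithm is cup product with an ample class, whose $n$-th power is nonzero. So the manifolds of Theorems \ref{toric} and \ref{three} cannot occur on the B side of a mirror pair in the sense of \cite{Mo}. Their moduli spaces also contain no limit to which the metric SYZ theorem of \cite{Li} applies. We do not prove that they have no special Lagrangian fibration at interior points of moduli.

We do not know whether the bound $n-d+2$ is attained, nor the smallest dimension of an anticanonical example. The class $L$ is not nef, and it remains open whether a CY complete intersection of \emph{ample} divisors in a smooth toric variety always has a degeneration with maximal unipotent monodromy.

\end{document}
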